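\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\D}{\mathbf{D}}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\dz}{\partial_z}
\newcommand{\dzb}{\partial_{\overline z}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Log}{Log}

\begin{document}

\title[Stability from partial Cauchy data]
{Logarithmic stability from partial Cauchy data for bounded measurable
conductivities in two dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In a simply connected planar domain, the Dirichlet-to-Neumann map on an
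arbitrary boundary arc determines a bounded measurable, possibly
anisotropic, conductivity with a logarithmic modulus of continuity. No
regularity is assumed. The error is measured in a metric for
$G$-convergence, after a quasiconformal change of variables. For scalar
conductivities with any positive Sobolev regularity we obtain logarithmic
stability in $L^2$, which is optimal up to the exponent. In both cases $N^2$
measurements on the arc already give accuracy $N^{-\alpha}$. The proofs use
complex geometrical optics solutions of Airy type, whose form passes from one
medium to the other because they have no critical points.
\end{abstract}

\maketitle

\section{\bf Introduction}

We study how accurately a planar conductivity can be recovered from voltages
and currents on one small arc of the boundary, when nothing is known about it
except an upper and a lower bound. This is the stability question in
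Calder\'on's problem \cite{C}, with partial data and without a priori
smoothness.

For data on the whole boundary, uniqueness in two dimensions is due to Nachman
\cite{N} for conductivities with two derivatives, to Brown and Uhlmann
\cite{BU} for one derivative, and to Astala and P\"aiv\"arinta \cite{AP} for
$L^\infty$. Anisotropic conductivities are determined up to a change of
variables \cite{S}, \cite{ALP}, and Bukhgeim \cite{Bu} treated general
potentials. Imanuvilov, Uhlmann and Yamamoto \cite{IUY} proved that any open
subset of the boundary suffices if the coefficients have a few derivatives;
see \cite{GT} for Riemann surfaces. In \cite{ALP}, measurable conductivities
are recovered from an arc on which both the Dirichlet-to-Neumann and the
Neumann-to-Dirichlet map are known.

Logarithmic stability was first proved by Alessandrini \cite{A}, in dimensions
$n\ge3$. In the plane, with full data, it holds under an a priori bound in
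$C^{1+s}$ \cite{BBR}, in $C^s$ \cite{BFR}, or in $H^s$ \cite{CFR}. General
integral moduli of continuity are treated in \cite{FP}. Some hypothesis of
this kind is needed for an estimate of the coefficient in norm. Indeed, a
rapidly oscillating conductivity can have almost the same data as its
homogenized limit, which is in general anisotropic. For arbitrary measurable
conductivities one must therefore ask for stability with respect to
$G$-convergence, modulo changes of variables; see \cite{KV}, \cite{AC},
\cite{FKR}. Compactness arguments give statements of this type, but they give
no rate. Our aim is to prove a logarithmic rate, and to do so with data on one
arc.

Let $\Omega\subset\R^2$ be a bounded simply connected Lipschitz domain. Let
$\Gamma\subset\partial\Omega$ be an open arc with distinct endpoints, and put
$\Gamma_0=\partial\Omega\setminus\Gamma$. Fix $K\ge2$. We write $\Sigma_K$ for
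the set of measurable real symmetric matrix functions $\sigma$ on $\Omega$
with $K^{-1}I\le\sigma\le KI$. Let
$X=\{f\in H^{1/2}(\partial\Omega):f|_{\Gamma_0}=0\}$. For $f\in X$ let $u_f$
solve
\[
\dv(\sigma\nabla u_f)=0\ \text{ in }\Omega,\qquad u_f|_{\partial\Omega}=f .
\]
The partial Dirichlet-to-Neumann map $\Lambda_\sigma:X\to X^*$ is given by
\[
\langle\Lambda_\sigma f,f'\rangle=\int_\Omega\sigma\nabla u_f\cdot\nabla u_{f'}\,dx .
\]
We write $\Lambda_0$ for this map when $\sigma=I$, and give $X$ the inner
product $\langle\Lambda_0f,f'\rangle$. The resulting norm is equivalent to
that of $H^{1/2}$.

Let $G_\sigma:L^2(\Omega)\to L^2(\Omega)$ be the inverse of
$-\dv(\sigma\nabla\,\cdot\,)$ with the Dirichlet condition. The distance
$\|G_\sigma-G_{\sigma'}\|$ metrizes $G$-convergence on each class $\Sigma_K$.
We call a homeomorphism $\Phi$ of $\overline\Omega$ \emph{admissible} if it is
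$K^2$-quasiconformal in $\Omega$ and fixes $\Gamma$ pointwise. The
conductivity
\[
\Phi^*\sigma=(\det D\Phi)\,(D\Phi)^{-1}(\sigma\circ\Phi)(D\Phi)^{-T}\in\Sigma_{K^3}
\]
then has the same partial data as $\sigma$.

\begin{theorem}\label{main}
There are $C,\alpha>0$, depending only on $\Omega,\Gamma,K$, with the
following property. If $\sigma_1,\sigma_2\in\Sigma_K$, $0<\varepsilon\le1/3$
and $\|\Lambda_{\sigma_1}-\Lambda_{\sigma_2}\|_{X\to X^*}\le\varepsilon$, then
there is an admissible $\Phi$ such that
\[
\|G_{\sigma_1}-G_{\Phi^*\sigma_2}\|_{L^2(\Omega)\to L^2(\Omega)}
\le C|\log\varepsilon|^{-\alpha}.
\]
If $\Lambda_{\sigma_1}=\Lambda_{\sigma_2}$, then $\sigma_1=\Phi^*\sigma_2$ for
an admissible $\Phi$.
\end{theorem}

Thus every conductivity in $\Sigma_K$ that fits the data within the noise
level is close to the true one in this sense, however wildly either of them
oscillates. For scalar conductivities, any amount of Sobolev regularity
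removes the change of variables and gives an estimate in norm.

\begin{theorem}\label{iso}
Let $s,E>0$. There are $C,\alpha>0$, depending only on $\Omega,\Gamma,K,s,E$,
with the following property. If $\sigma_j=\gamma_jI\in\Sigma_K$,
$\|\gamma_j\|_{H^s(\Omega)}\le E$, $0<\varepsilon\le1/3$ and
$\|\Lambda_{\sigma_1}-\Lambda_{\sigma_2}\|_{X\to X^*}\le\varepsilon$, then
\[
\|\gamma_1-\gamma_2\|_{L^2(\Omega)}\le C|\log\varepsilon|^{-\alpha}.
\]
\end{theorem}

This covers conductivities of bounded variation, and the conductivity need not
be known near any part of the boundary. By Mandache's examples \cite{M}, a
power of the logarithm is the best possible modulus here, even for smooth
conductivities and full data. So restricting the data to an arc costs at most
a change of the exponent.

Both theorems follow from a statement about finitely many measurements. Let
$\kappa$ map $\Omega$ conformally onto the half disc
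$\D^+=\{|z|<1,\ \im z>0\}$, with $\Gamma$ going to the semicircle. The
functions $e_m=\sqrt{2/(\pi m)}\,\im\kappa^m|_{\partial\Omega}$, $m\ge1$, form
an orthonormal basis of $X$. Put
\[
M_{mn}(\sigma)=\langle\Lambda_0e_n,(\Lambda_\sigma+\Lambda_0)^{-1}\Lambda_0e_m\rangle .
\]
These numbers are the voltage responses to fixed currents on $\Gamma$, when
the body is joined along $\Gamma$ to a homogeneous copy of itself.

\begin{theorem}\label{finite}
The estimates of Theorems \ref{main} and \ref{iso} hold with $N^{-\alpha}$ in
place of $|\log\varepsilon|^{-\alpha}$ if the hypothesis on
$\Lambda_{\sigma_1}-\Lambda_{\sigma_2}$ is replaced by
\begin{equation}\label{data}
|M_{mn}(\sigma_1)-M_{mn}(\sigma_2)|\le e^{-N},\qquad 1\le m,n\le N .
\end{equation}
\end{theorem}

In the scalar estimate no rate faster than a power of $N$ is possible. To see
this, apply the Borsuk--Ulam theorem in the span of $N^2+1$ disjoint bumps of
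width comparable to $1/N$. It gives a function $q$ with $\|q\|_{C^1}\le1/2$
and $\|q\|_{L^2}\ge cN^{-2}$ such that $1+q$ and $1-q$ have the same $N^2$
measurements.

We know of no earlier explicit modulus of continuity for arbitrary measurable
conductivities, even with full data. Theorem \ref{iso} extends the estimates
of \cite{BFR} and \cite{CFR}, in their $L^2$ form, from the whole boundary to
an arbitrary arc. The recent preprint \cite{O1} proves uniqueness from one
boundary patch for smooth metrics in dimensions $n\ge3$. The preprint
\cite{O2} gives distinct measurable scalar conductivities in three dimensions
with the same full data. In two respects our setting is narrower than that of
\cite{IUY}: the domain is simply connected, and we do not treat general
complex potentials. We do not determine the best exponent $\alpha$.

Here is the idea of the proof. After a reflection, solutions become
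quasiregular maps of the plane, and the data associate to each solution in the
first medium a solution in the second. We construct a solution $h\circ\phi$ in
the first medium, where $\phi$ is quasiconformal and $\log h'$ is a large real
cubic polynomial. It has no critical points. By the argument principle its
partner has none either, and this forces the partner to have the same form.
Green's identity then equates two integrals of Airy type, one in each medium.
Each of them concentrates at a single point, at a rate that depends only on
$K$.

Several ingredients are borrowed. Exponentials of quasiconformal maps were
used in \cite{AP}, and reflection in \cite{ALP}. Phases with critical points
come from \cite{Bu}, and phases that are real on $\Gamma_0$ from \cite{IUY}.
The passage from the absence of zeros to a point evaluation is in the spirit
of the Gleason--Kahane--\.Zelazko theorem \cite{G}, \cite{KZ}. The last step
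in the proof of Theorem \ref{main} is a quantitative form of Tartar's method
of oscillating test functions \cite{T}. We use no scattering transform and no
earlier uniqueness theorem.

Section 2 sets up the reflected problem. In Section 3 we construct the complex
geometrical optics solutions, and in Section 4 we prove the theorems. The
Appendix contains an estimate for Airy integrals and an approximation result.

\section{\bf Reflection and quasiregular solutions}

\noindent{\bf Notations.}
We identify $\R^2$ with $\C$. The open upper half plane is $\HH$, $B(x,r)$ is
an open disc, $B_r=B(0,r)$ and $\D=B_1$. We write $\osc(g;x,r)$ for the
diameter of $g(B(x,r))$. A function is \emph{symmetric} if
$g(\overline z)=\overline{g(z)}$. A symmetric entire function is called
\emph{real entire}. The letters $C,c$ denote positive constants that depend
only on $\Omega,\Gamma,K$, and on $s,E$ in the proof of Theorem \ref{iso}.
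They may change from line to line, also when they occur as exponents.

Since $\Lambda_\sigma\ge0$, the operator
$(\Lambda_\sigma+\Lambda_0)^{-1}:X^*\to X$ has norm at most one. Hence
$|M_{mn}(\sigma)|\le1$, and the resolvent identity gives
\[
|M_{mn}(\sigma_1)-M_{mn}(\sigma_2)|\le\|\Lambda_{\sigma_1}-\Lambda_{\sigma_2}\|.
\]
So the estimates of Theorems \ref{main} and \ref{iso} follow from Theorem
\ref{finite} with $N=\lfloor|\log\varepsilon|\rfloor$. \emph{From now on we
assume \eqref{data}, and that $N$ exceeds a sufficiently large constant.} For
bounded $N$ the estimates are trivial, with $\Phi$ the identity.

Let $\Sc$ be the set of symmetric $K$-quasiconformal homeomorphisms $\phi$ of
$\C$ that are holomorphic in $|z|>4$ and satisfy $\phi(z)=z+O(1/z)$ at
infinity. We use the following standard facts; see \cite{AIM}.

\begin{itemize}
\item[(Q1)] A nonconstant $K$-quasiregular map on a disc $B(x,R)$ has the form
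$h\circ\psi$, where $h$ is holomorphic and $\psi:B(x,R)\to\D$ is a
$K$-quasiconformal homeomorphism with $|\psi(z)|\le16(|z-x|/R)^{1/K}$. In
particular it obeys the maximum principle, and its zeros have positive index.
A nonconstant symmetric $K$-quasiregular map on $\C$ that is holomorphic in
$|z|>4$ has the form $h\circ\phi$, with $h$ real entire and $\phi\in\Sc$.

\item[(Q2)] If $g$ is $K$-quasiregular in $B(x,2R)$ and $r\le R$, then
\begin{align*}
\osc(g;x,r)&\le C(r/R)^{1/K}\|Dg\|_{L^2(B(x,2R))},\\
\|Dg\|_{L^2(B(x,R))}&\le C\sup\nolimits_{B(x,2R)}|g|.
\end{align*}

\item[(Q3)] The set $\Sc$ is compact for locally uniform convergence. Its
elements are uniformly quasisymmetric and satisfy $|\phi(z)-z|\le C_0$. On
bounded sets, $\phi$ and $\phi^{-1}$ are uniformly bounded in $C^{1/K}$ and in
$W^{1,p}$, for some $p=p(K)>2$.

\item[(Q4)] Lipschitz Jordan domains are quasidiscs, so $\kappa$ extends to a
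quasiconformal map of $\C$. In particular $\kappa$ and $\kappa^{-1}$ are
H\"older continuous and belong to $W^{1,p}$ for some $p>2$.
\end{itemize}

Every $\phi\in\Sc$ preserves $\R$ and $\HH$. Therefore, for $x$ in a fixed
bounded subset of $\HH$,
\begin{equation}\label{height}
\im\phi(x)\ge c(\im x)^K,\qquad \im\phi^{-1}(x)\ge c(\im x)^K .
\end{equation}
We fix a constant $R_0>2C_0+5$ such that $|\phi'(z)-1|\le1/2$ for $|z|\ge R_0$
and all $\phi\in\Sc$.

We transport $\sigma_1,\sigma_2$ to $\D^+$ by $\kappa$, keeping their names.
This preserves the ellipticity bounds, the energy forms and the numbers
$M_{mn}$. Scalar conductivities remain scalar. We extend $\sigma_j$ by $I$ to
the rest of $\HH$. Then we extend it to $\C$ by
$\sigma_j(\overline z)=S\sigma_j(z)S$, where $S=\operatorname{diag}(1,-1)$.

A real solution $u$ of $\dv(\sigma_j\nabla u)=0$ on a simply connected domain
has a stream function $v$, defined up to a constant by
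\begin{equation}\label{system}
\sigma_j\nabla u=(-\partial_2v,\partial_1v).
\end{equation}
Equivalently, $dv\wedge d\varphi=\sigma_j\nabla u\cdot\nabla\varphi\,dx$ for
all $\varphi$. We say that $g=v+iu$ solves \eqref{system}. Its Jacobian is
$J_g=\sigma_j\nabla u\cdot\nabla u$, and
$|\nabla u|^2+|\nabla v|^2\le(K+K^{-1})J_g$. So $g$ is $K$-quasiregular, and it
is holomorphic where $\sigma_j=I$. The system can be written as
\begin{equation}\label{beltrami}
\dzb g=\mu_j\dz g+\nu_j\overline{\dz g},\qquad
|\mu_j|+|\nu_j|\le\frac{K-1}{K+1},
\end{equation}
where $\mu_j,\nu_j$ are symmetric and vanish outside $\D$
\cite[Chapter 16]{AIM}.

Let $\E_j$ be the real vector space of symmetric solutions
$g\in W^{1,2}_{loc}(\C)$ of \eqref{system}. We put
\[
\|g\|=\sup_{z\in\C}e^{-|z|^2}|g(z)|\in[0,\infty].
\]
By (Q2), on each fixed bounded set we have
\begin{equation}\label{holder}
|g(z)-g(z')|\le C|z-z'|^{1/K}\|g\|,\qquad g\in\E_j .
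\end{equation}

The data enter the proof only through the next proposition.

\begin{proposition}\label{transfer}
For each $g\in\E_1$ there is exactly one $Tg\in\E_2$ such that $Tg-g\to0$ at
infinity. The map $T:\E_1\to\E_2$ is a linear bijection, and for $0<d\le1$
\begin{equation}\label{exterior}
\sup_{|z|\ge1+d}|Tg-g|\le Cd^{-1}e^{-dN/3}\sup_{|z|=2}|g| .
\end{equation}
Moreover $c\|g\|\le\|Tg\|\le C\|g\|$. If
$\Lambda_{\sigma_1}=\Lambda_{\sigma_2}$, then $Tg=g$ outside $\D$.
\end{proposition}

\begin{proof}
An element $g=v+iu$ of $\E_j$ has a Laurent series $\sum a_nz^n$ in $|z|>1$,
with real coefficients. Thus
\[
u(re^{i\theta})=\sum_{n\ge1}(a_nr^n-a_{-n}r^{-n})\sin n\theta,\qquad r>1 .
\]
Let $f\in X$ be the trace of $u$ on $\partial\D^+$, and put
$a=\sum_{n\ge1}a_n\sin n\theta$. The radial derivative of $u$ on the outer
side of the semicircle is $\Lambda_0(2a-f)$. So continuity of the flux means
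that
\begin{equation}\label{flux}
(\Lambda_{\sigma_j}+\Lambda_0)f=2\Lambda_0a .
\end{equation}
In the basis $e_m$ this reads
\begin{equation}\label{coefficients}
a_{-n}=a_n-2\sum_{m\ge1}\sqrt{m/n}\,M_{mn}(\sigma_j)a_m,\qquad n\ge1 .
\end{equation}

Conversely, let a real entire function $\sum_{n\ge0}a_nz^n$ be given. Equation
\eqref{flux} determines $f$, and hence a solution $u$ in $\HH$ that vanishes
on $\R$. Its odd extension is a solution in $\C$. The stream function is even,
and its additive constant is fixed by $a_0$. So $\E_1$ and $\E_2$ are both
parametrized by the real entire functions, and $T$ is the resulting
identification. The last assertion follows from \eqref{coefficients}.

We have $|a_m|\le2^{-m}\sup_{|z|=2}|g|$. By \eqref{coefficients}, for
$|z|\ge1+d$ the difference $|Tg-g|$ is at most $\sup_{|z|=2}|g|$ times
\[
2\sum_{m,n\ge1}\sqrt m\,2^{-m}(1+d)^{-n}|M_{mn}(\sigma_1)-M_{mn}(\sigma_2)| .
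\]
By \eqref{data} and $|M_{mn}|\le1$, this sum is at most
$Cd^{-1}(e^{-N}+(2/3)^N+(1+d)^{-N})$. This proves \eqref{exterior}. The case
$d=1$ and the maximum principle in $B_2$ give $\|Tg\|\le C\|g\|$. The reverse
inequality follows by exchanging the two media.
\end{proof}

Next we show that any holomorphic pattern is realized by a solution, up to a
quasiconformal change of variables. The fixed point argument is of a classical
kind; compare \cite[Chapter 8]{AIM}.

\begin{proposition}\label{exist}
Let $\phi\mapsto h_\phi$ be a continuous map from $\Sc$ to the nonconstant
real entire functions, with the topology of locally uniform convergence. For
each $j$ there is $\phi\in\Sc$ such that $h_\phi\circ\phi\in\E_j$.
\end{proposition}

\begin{proof}
Let $\mathcal N$ be the closed convex set of symmetric functions
$q\in L^2(\D)$ with $|q|\le1$. Let $\dzb^{-1}$ be the Cauchy transform and
$\mathcal B=\dz\dzb^{-1}$ the Beurling transform, which is an isometry of
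$L^2(\C)$. For $q\in\mathcal N$, the contraction principle gives a unique
solution $\varrho\in L^2(\D)$ of
\[
\varrho=\mu_j(1+\mathcal B\varrho)+q\nu_j\overline{(1+\mathcal B\varrho)} .
\]
It is symmetric by uniqueness. The map $\phi_q=z+\dzb^{-1}\varrho$ is the
principal solution of a Beltrami equation, so $\phi_q\in\Sc$. If $\varrho'$
corresponds to $q'$, then
\[
\|\varrho'-\varrho\|_{L^2}\le C\|(q'-q)(1+\mathcal B\varrho)\|_{L^2(\D)} .
\]
The right side tends to zero as $q'\to q$ in $\mathcal N$. Since $\Sc$ is
compact, it follows that $q\mapsto\phi_q$ is continuous.

For $\phi\in\Sc$ put $q_\phi=\overline{h_\phi'\circ\phi}\,/\,(h_\phi'\circ\phi)$.
The denominator has only isolated zeros. By dominated convergence,
$\phi\mapsto q_\phi$ is continuous from $\Sc$ to $\mathcal N$. The composite
map of $\mathcal N$ to itself is continuous and has relatively compact image.
By Schauder's theorem it has a fixed point $q$. For $\phi=\phi_q$ we have
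$\dzb\phi=\mu_j\dz\phi+q_\phi\nu_j\overline{\dz\phi}$. Multiplication by
$h_\phi'\circ\phi$ gives \eqref{beltrami} for $h_\phi\circ\phi$.
\end{proof}

Taking $h_\phi(\zeta)=\zeta$, we obtain homeomorphisms
$\Psi_j\in\Sc\cap\E_j$. They satisfy $T\Psi_1=\Psi_2$.

\section{\bf Complex geometrical optics solutions}

We shall use solutions of the form
\begin{equation}\label{cgo}
F=h_1\circ\phi_1\in\E_1,\qquad \phi_1\in\Sc,\qquad h_1'=e^{P_1},
\end{equation}
where $h_1$ is real entire and $P_1$ is a nonconstant real polynomial of
degree at most three. Fix a real radial function $\chi\in C_0^\infty(B_4)$
that equals one on $B_3$, and put
\[
\widehat F=F+\chi\,(TF-F),\qquad \mathcal A=\{3\le|z|\le4\}.
\]
Then $\widehat F=TF$ in $B_3$ and $\widehat F=F$ outside $B_4$. Outside
$\mathcal A$, the function $\widehat F$ solves \eqref{system} with $j=2$. We
show that it is again of the form \eqref{cgo}.

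\begin{proposition}\label{shape}
Suppose that the coefficients of $P_1$ are bounded by $L$, where
$1\le L\le N^{4/5}$. Then
\begin{equation}\label{glue}
|D(\widehat F-F)|\le e^{-N/4}\quad\text{on }\mathcal A ,
\end{equation}
and $\widehat F=h_2\circ\phi_2$, where $\phi_2\in\Sc$ and $h_2'=e^{P_2}$. Here
$P_2$ is a real polynomial with the same degree and leading coefficient as
$P_1$. Its coefficients are bounded by $CL$, and
$P_2\circ\phi_2-P_1\circ\phi_1\to0$ at infinity.
\end{proposition}

\begin{proof}
Since $T$ fixes real constants, we may assume $h_1(0)=0$. Then
$|F|\le e^{CL}$ on $|z|=2$. So \eqref{glue} follows from \eqref{exterior} with
$d=1$ and Cauchy's estimates.

The map $\phi_1$ is holomorphic and univalent in $|z|>1$. Hence
$|\phi_1'|\ge c$ and $|F'|\ge e^{-CL}$ on $\mathcal A$. By \eqref{glue} we get
$|\dzb\widehat F|\le\frac13|\dz\widehat F|$ there. As $K\ge2$, the map
$\widehat F$ is $K$-quasiregular in the whole plane. By (Q1),
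$\widehat F=h_2\circ\phi_2$ with $\phi_2\in\Sc$ and $h_2$ real entire.

For $|z|\ge R_0$ we differentiate the identity $\widehat F=F$ and find
\[
h_2'\circ\phi_2=\exp\big(P_1\circ\phi_1+\Log\phi_1'-\Log\phi_2'\big).
\]
So $h_2'$ has a continuous logarithm near infinity. By the argument principle
it has no zeros in $\C$. Therefore $h_2'=e^{P_2}$, where $P_2$ is entire and
\[
P_2\circ\phi_2=P_1\circ\phi_1+\Log\phi_1'-\Log\phi_2',\qquad |z|\ge R_0 .
\]
Since $\phi_j(z)=z+O(1/z)$, Liouville's theorem shows that $P_2$ is a
polynomial with the stated leading term. It is real by symmetry. It is bounded
by $CL$ on $\phi_2(\partial B_{R_0})$, a curve that surrounds $\D$. This
bounds its coefficients.
\end{proof}

Now we take $P_1$ cubic. Put
\[
\lambda_0=-1,\qquad\lambda_1=e^{i\pi/3},\qquad\lambda_2=e^{-i\pi/3}.
\]
These three numbers differ from $1$, and their sum is zero.

\begin{proposition}\label{point}
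Let $|x|\le2$, $\im x\ge N^{-1/(12K)}$ and
$\lambda\in\{\lambda_0,\lambda_1,\lambda_2\}$. There is a point
$y\in\overline\HH$ with $|y|\le C$ and the following property. For every
$g_1\in\E_1$ with $\|g_1\|<\infty$, and $g_2=Tg_1$, we have
\begin{equation}\label{pointest}
\big|\im\lambda\big(g_1(x)-g_2(y)\big)\big|
\le C\osc(g_1;x,r)+C\osc(g_2;y,r)+Ce^{-cN^{1/4}}\|g_1\|,
\end{equation}
where $r=CN^{-1/(12K)}$.
\end{proposition}

\begin{proof}
We use the Airy integrals $A(b)$ and $Z(P)$ defined in the Appendix.

\emph{Step 1. The solution.}
By Proposition \ref{airy} A) there is $b\in[N^{1/3},2N^{1/3}]$ with
$A(b)/|A(b)|=\lambda$. For $\phi\in\Sc$ define
\[
P_\phi(\zeta)=\frac{w^3}3+bw,\qquad
w=\sqrt b\ \frac{\zeta-\re\phi(x)}{\im\phi(x)},\qquad
h_\phi(\zeta)=\int_0^\zeta e^{P_\phi}.
\]
Proposition \ref{exist} gives a solution \eqref{cgo} with $P_1=P_{\phi_1}$.
The critical points of $P_1$ are $\zeta_1=\phi_1(x)$ and $\overline{\zeta_1}$.
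Its leading coefficient is $\tau/3$, where $\tau=b^{3/2}(\im\zeta_1)^{-3}$. By
\eqref{height},
\begin{equation}\label{tau}
cN^{1/2}\le\tau\le CN^{3/4}.
\end{equation}
All coefficients of $P_1$ are bounded by $C\tau$. So Proposition \ref{shape}
applies and gives $\phi_2$ and $P_2$.

\emph{Step 2. Two concentrated measures.}
Let $\mathcal L$ be the following path. It runs along the real axis from
$-\infty$ to $-R_0$, then along the upper half of $\partial B_{R_0}$ to
$R_0e^{i\pi/3}$, and then radially to infinity. On $\mathcal L$ we have
$\widehat F=F$. The curve $\phi_j(\mathcal L)$ stays within distance $C_0$ of
$\mathcal L$. By Cauchy's theorem,
\[
Z(P_1)=\int_{\mathcal L}dF=Z(P_2).
\]
Call this number $Z$. Then $Z=\lambda|Z|$ and
$|Z|=\tau^{-1/3}|A(b)|\ge c/N$.

Proposition \ref{airy} B) now applies to both polynomials. It gives contours
$\mathcal C_j$ through points $\zeta_j\in\overline\HH$, where $\zeta_1$ is the
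point defined above. The complex measures $dm_j=Z^{-1}e^{P_j}d\zeta$ on
$\mathcal C_j$ satisfy
\begin{equation}\label{conc}
\int dm_j=1,\qquad\int e^{\tau|\zeta-\zeta_j|^3/12}\,|dm_j|\le C .
\end{equation}
The coefficients of $P_2/\tau$ are bounded, so $|\zeta_2|\le C$. We put
$y=\phi_2^{-1}(\zeta_2)$. This point does not depend on $g_1$.

\emph{Step 3. Green's identity.}
Let $v+iu$ and $V+iU$ solve \eqref{system} for the same $j$. Since the matrix
$\sigma_j$ is symmetric,
\begin{equation}\label{closed}
\im\big(d(v+iu)\wedge d(V+iU)\big)=dv\wedge dU-dV\wedge du=0 .
\end{equation}
Put $\widetilde g_j=g_j\circ\phi_j^{-1}$ and
$\omega_j=\im(\widetilde g_j\,e^{P_j}d\zeta)$. These one-forms have continuous
coefficients in $W^{1,2}_{loc}$. By the chain rule and \eqref{closed},
$d\omega_1=0$, and $d\omega_2$ is supported in $\phi_2(\mathcal A)$. On
$\mathcal A$ we have $dg_2\wedge dF=0$, because both functions are holomorphic
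there. Hence \eqref{glue} gives
\[
\int|d\omega_2|\le C\int_{\mathcal A}|Dg_2|\,|D(\widehat F-F)|\,dx
\le Ce^{-N/4}\|g_1\| .
\]

We deform $\phi_j(\mathcal L)$ first to $\mathcal L$ and then to
$\mathcal C_j$. Stokes' formula holds for $\omega_j$, as one sees by
mollification. There is no contribution from infinity. Indeed, the deformations
take place in sectors where $\re P_j\le-c\tau|\zeta|^3$ for large $|\zeta|$,
while $|\widetilde g_j|\le Ce^{2|\zeta|^2}\|g_1\|$. By the choice of $R_0$, the
first deformation, along straight segments, avoids $\phi_2(\mathcal A)$. For
the second, we close up $\mathcal L$ and $\mathcal C_j$ by two distant arcs.
The resulting curve consists of a bounded number of segments and circular
arcs, so its winding number about any point is bounded. Consequently
\[
\Big|\int_{\mathcal C_j}\omega_j-\im\int_{\mathcal L}g_j\,dF\Big|
\le Ce^{-N/4}\|g_1\|,\qquad j=1,2 .
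\]

On $\mathcal L$ we have $|g_1-g_2|\le Ce^{-N/3}\|g_1\|$, by \eqref{exterior}.
Also $\int_{\mathcal L}|dF|\le e^{C\tau}$. We subtract the two relations,
divide by $|Z|$ and use \eqref{tau}. This gives
\begin{equation}\label{identity}
\Big|\im\lambda\Big(\int\widetilde g_1\,dm_1-\int\widetilde g_2\,dm_2\Big)\Big|
\le Ce^{-N/5}\|g_1\| .
\end{equation}

\emph{Step 4. Localization.}
Let $t=N^{-1/12}$, so that $\tau t^3\ge cN^{1/4}$. We have
\[
|\widetilde g_j(\zeta)|\le Ce^{2|\zeta-\zeta_j|^2}\|g_1\|
\le Ce^{\tau|\zeta-\zeta_j|^3/24}\|g_1\| .
\]
Split $\mathcal C_j$ at $|\zeta-\zeta_j|=t$. By \eqref{conc},
\[
\Big|\int\widetilde g_j\,dm_j-\widetilde g_j(\zeta_j)\Big|
\le C\osc(\widetilde g_j;\zeta_j,t)+Ce^{-\tau t^3/24}\|g_1\| .
\]
By (Q3), $\phi_j^{-1}$ maps $B(\zeta_j,t)$ into the disc of radius
$r=Ct^{1/K}$ about $\phi_j^{-1}(\zeta_j)$. So \eqref{pointest} follows from
\eqref{identity}.
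\end{proof}

\section{\bf Proof of the theorems}

The point $y$ in Proposition \ref{point} depends on $\lambda$, and we do not
yet know that it varies regularly with $x$. We first show that one
quasiconformal map serves for all $x$ and $\lambda$.

\begin{proposition}\label{map}
There are a constant $\beta\in(0,1/12]$ and a symmetric $K^2$-quasiconformal
homeomorphism $\Phi$ of $\C$, equal to the identity outside $\D$, with the
following property. Let $\rho=N^{-\beta}$. For all $x\in\overline\D$, all
$g_1\in\E_1$ with $\|g_1\|<\infty$, and $g_2=Tg_1$,
\begin{equation}\label{local}
|g_1(x)-g_2(\Phi(x))|\le C\osc(g_1;x,\rho)+C\osc(g_2;\Phi(x),\rho)
+Ce^{-cN^{1/4}}\|g_1\| .
\end{equation}
In particular,
\begin{equation}\label{uniform}
\sup_{\D}|g_1-g_2\circ\Phi|\le CN^{-\beta/K}\|g_1\| .
\end{equation}
If $\Lambda_{\sigma_1}=\Lambda_{\sigma_2}$, then $\Phi$ can be chosen
independently of $N$.
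\end{proposition}

\begin{proof}
Put $\Phi_0=\Psi_2^{-1}\circ\Psi_1$ and $\eta=N^{-1/(12K^2)}$. Let
$\delta=N^{-\beta_0}$, where $0<\beta_0<1/(12K^3)$ will be fixed below.

\emph{Step 1. The three points are close to $\Phi_0(x)$.}
Let $|x|\le2$ and $\im x\ge\delta$. Let $y_l$ be the point of Proposition
\ref{point} for $\lambda=\lambda_l$. By \eqref{pointest} and \eqref{holder},
\begin{equation}\label{three}
\big|\im\lambda_l\big(g_1(x)-Tg_1(y_l)\big)\big|\le C\eta\|g_1\|,\qquad l=0,1,2 .
\end{equation}
Take $l=0$ and $g_1=\Psi_1$. By \eqref{height} we get
$\im\Psi_2(y_0)\ge c\delta^K$, and so $\im y_0\ge c\delta^{K^2}$. Next we add
the three expressions in \eqref{three}. Since $\sum\lambda_l=0$ and $T^{-1}$
is bounded, we obtain
\begin{equation}\label{sum}
\Big|\sum_{l=0}^2\im\big(\lambda_lg(y_l)\big)\Big|\le C\eta\|g\|,\qquad g\in\E_2 .
\end{equation}

We test \eqref{sum} on interpolating solutions. Let $Y\subset\{y_1,y_2\}$ be
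nonempty, suppose that $t=\dist(y_0,Y)>0$, and let $|a|=1$. For $\phi\in\Sc$
put
\[
h_\phi(\zeta)=(a'\zeta+a'')\prod_{y\in Y}\big(\zeta-\phi(y)\big)
\big(\zeta-\overline{\phi(y)}\big),
\]
where $a',a''\in\R$ are determined by $h_\phi(\phi(y_0))=a$. At
$\zeta=\phi(y_0)$, each factor of the product has modulus at least $ct^K$.
Also $\im\phi(y_0)\ge c\delta^{K^3}$. Hence $|a'|+|a''|\le C(t\delta)^{-C}$.
Proposition \ref{exist} gives $g\in\E_2$ with
\[
g(y_0)=a,\qquad g|_Y=0,\qquad\|g\|\le C(t\delta)^{-C}.
\]

Let $t_l=|y_l-y_0|$. The indices $1$ and $2$ play the same role, so we may
assume $t_1\le t_2$. If $t_1>0$, take $Y=\{y_1,y_2\}$ and $a=i$. Then
\eqref{sum} gives
\[
1\le C\eta\,(t_1\delta)^{-C}.
\]
If $t_2>0$, take $Y=\{y_2\}$ and $a=i/(\lambda_0+\lambda_1)$. Then \eqref{sum}
and \eqref{holder} give
\[
1\le C\big(\eta+t_1^{1/K}\big)(t_2\delta)^{-C}.
\]
Thus $t_1\le t_2\le C\eta^c\delta^{-C}$. We insert this in \eqref{three} with
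$g_1=\Psi_1$ and find $|\Psi_1(x)-\Psi_2(y_0)|\le C\eta^c\delta^{-C}$. Since
$\Psi_2^{-1}$ is H\"older continuous,
\begin{equation}\label{near}
|y_l-\Phi_0(x)|\le C\eta^c\delta^{-C},\qquad l=0,1,2 .
\end{equation}
The exponents here do not depend on $\beta_0$. We fix $\beta_0$ so small that
the right side is at most $CN^{-c}$.

\emph{Step 2. The map $\Phi$.}
If $\Lambda_{\sigma_1}=\Lambda_{\sigma_2}$, then $\Phi_0$ is the identity
outside $\D$, and we take $\Phi=\Phi_0$. In general let $d=N^{-1/2}$. By
\eqref{exterior} and (Q3),
\[
|\Phi_0(z)-z|\le Ce^{-c\sqrt N},\qquad 1+d\le|z|\le2 .
\]
In this annulus both $z$ and $\Phi_0(z)$ lie outside $\overline\D$, so
$\Phi_0$ is holomorphic there. Let $\chi_d$ be a radial cutoff with
$|\nabla\chi_d|\le C/d$ that equals one on $B_{1+2d}$ and vanishes outside
$B_{1+3d}$. Put $\Phi_1=z+\chi_d(\Phi_0-z)$. In the transition region,
Cauchy's estimates give $|D\Phi_1-I|\le Cd^{-1}e^{-c\sqrt N}$. So $\Phi_1$ is
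$K^2$-quasiregular in $\C$. It is the identity near infinity, and hence a
homeomorphism. We define
\[
\Phi(z)=(1+3d)^{-1}\Phi_1\big((1+3d)z\big).
\]
This map is symmetric and equals the identity outside $\D$. By H\"older
continuity, $|\Phi-\Phi_0|\le CN^{-c}$ on $\overline\D$.

\emph{Step 3. The estimate.}
By symmetry it suffices to treat $x\in\overline{\D^+}$. We apply Step 1 and
Proposition \ref{point} at the point $x+i\delta$. By \eqref{near} and Step 2,
the resulting points $y_l$ lie within $CN^{-c}$ of $\Phi(x)$. For a small
constant $\beta$ we therefore have $B(x+i\delta,r)\subset B(x,\rho)$ and
$B(y_l,r)\subset B(\Phi(x),\rho)$. By \eqref{pointest}, each of the three
numbers $|\im\lambda_l(g_1(x)-g_2(\Phi(x)))|$ is bounded by the right side of
\eqref{local}. This proves \eqref{local}, and \eqref{uniform} follows from
\eqref{holder}.
\end{proof}

We can now prove the two estimates of Theorem \ref{finite}. As explained in
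Section 2, they imply those of Theorems \ref{main} and \ref{iso}.

\medskip
\noindent{\bf End of proof of Theorem \ref{main}}

\begin{proof}
The map $\Phi$ preserves $\D^+$, and $\kappa^{-1}\circ\Phi\circ\kappa$ is
admissible. We use the same letters for objects on $\Omega$ and their
transports to $\D^+$. Put $\sigma=\sigma_1$ and $\sigma'=\Phi^*\sigma_2$. Let
$f,f'$ be real functions of norm one in $L^2(\Omega)$, and let $w=G_\sigma f$
and $w'=G_{\sigma'}f'$. Then $\nabla w$ and $\nabla w'$ are bounded in $L^2$,
and
\begin{equation}\label{resolvent}
\big((G_\sigma-G_{\sigma'})f,f'\big)_{L^2(\Omega)}
=\int_{\D^+}(\sigma'-\sigma)\nabla w\cdot\nabla w'\,dx .
\end{equation}

Let $\delta>0$ be a new small parameter, and put $R=\delta^3$ and
$r=\delta^4$. Choose points $x_k\in\D^+$ at distance at least $3\delta$ from
$\partial\D^+$ and at least $cr$ from each other. Choose also nonnegative
functions $\chi_k\in C_0^\infty(B(x_k,r/2))$ with $|\nabla\chi_k|\le C/r$. We
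arrange that $\sum\chi_k\le1$, with equality at all points of $\D^+$ at
distance at least $4\delta$ from $\partial\D^+$.

By (Q4), the part of $\Omega$ where $\sum\chi_k\ne1$ has area at most
$C\delta^c$. By Meyers' estimate \cite{Me}, \cite{Gr},
$\|\nabla w\|_{L^p(\Omega)}\le C$ for some $p>2$. So inserting the factor
$\sum\chi_k$ changes the right side of \eqref{resolvent} by at most
$C\delta^c$.

Next we approximate $w$ near $x_k$ by a global solution. Let $w_k$ solve
$\dv(\sigma\nabla w_k)=0$ in $B(x_k,2R)$, with the boundary values of $w$. In
$\D^+$ the source term of $w$ is
$\widetilde f=(f\circ\kappa^{-1})|(\kappa^{-1})'|^2$. Hence
\[
\|\nabla(w-w_k)\|_{L^2(B(x_k,2R))}\le CR\|\widetilde f\|_{L^2(B(x_k,2R))}.
\]
On the union of these discs, $|(\kappa^{-1})'|\le C/\delta$ by Cauchy's
estimate. So the $L^2$ norm of $\widetilde f$ on this union is at most
$C/\delta$.

Let $g_k$ be the solution of \eqref{system} in $B(x_k,2R)$ with
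$\im g_k=w_k-w_k(x_k)$ and $g_k(x_k)=0$. By (Q2),
\[
\sup_{B(x_k,R)}|g_k|\le C\|\nabla w\|_{L^2(B(x_k,2R))}.
\]
Proposition \ref{runge} and (Q2) give $p_k=v_k+iu_k\in\E_1$ with
$\|p_k\|\le C\delta^{-C}$ and
\[
\|\nabla(w_k-u_k)\|_{L^2(B(x_k,r/2))}\le C(r/R)^2\|\nabla w\|_{L^2(B(x_k,2R))}.
\]
Each point lies in at most $C(R/r)^2$ of the discs $B(x_k,2R)$. Therefore
\[
\sum_k\|\nabla(w-u_k)\|^2_{L^2(B(x_k,r/2))}
\le C\frac{R^2}{r^2}\Big(\frac{R^2}{\delta^2}+\frac{r^4}{R^4}\Big)\le C\delta^2 .
\]
Thus \eqref{resolvent} equals
$\sum_k\int\chi_k(\sigma'-\sigma)\nabla u_k\cdot\nabla w'\,dx$, up to an error
$C\delta^c$.

Write $(Tp_k)\circ\Phi=v_k'+iu_k'$. This function solves \eqref{system} with
the conductivity $\sigma'$. We have
\[
(\sigma'-\sigma)\nabla u_k=(\sigma'\nabla u_k'-\sigma\nabla u_k)
+\sigma'\nabla(u_k-u_k').
\]
We use \eqref{system} for the first term and the equation of $w'$ for the
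second. Integration by parts gives
\begin{align*}
\int\chi_k(\sigma'-\sigma)\nabla u_k\cdot\nabla w'\,dx
={}&\int(v_k-v_k')\,d\chi_k\wedge dw'+\int_\Omega f'\chi_k(u_k-u_k')\,dx\\
&-\int(u_k-u_k')\,\sigma'\nabla\chi_k\cdot\nabla w'\,dx .
\end{align*}
By \eqref{uniform}, this is at most $CN^{-\beta/K}\delta^{-C}$ in modulus.
There are at most $Cr^{-2}$ indices $k$. We conclude that
\[
\|G_\sigma-G_{\sigma'}\|\le C\delta^c+CN^{-\beta/K}\delta^{-C}.
\]
Taking for $\delta$ a small negative power of $N$, we get the bound
$CN^{-\alpha}$.

If $\Lambda_{\sigma_1}=\Lambda_{\sigma_2}$, the same $\Phi$ works for all $N$,
so $G_\sigma=G_{\sigma'}$. Then the two energy forms agree on $H^1_0(\Omega)$.
Since the matrices are symmetric, $\sigma=\sigma'$.
\end{proof}

\noindent{\bf End of proof of Theorem \ref{iso}}

\begin{proof}
We may assume $s<1/2$. For $0<\ell<1$ there are smooth real symmetric
functions $\gamma_j^\ell$ on $\C$, with values in $[K^{-1},K]$ and equal to
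one outside a compact subset of $\D$, such that
\begin{equation}\label{smooth}
|\nabla\gamma_j^\ell|\le C/\ell,\qquad
\|\gamma_j-\gamma_j^\ell\|_{L^2(\D)}\le C\ell^c .
\end{equation}
To construct them, work first in $\Omega$. Replace $\gamma_j$ by $1$ within
distance $3t$ of $\partial\Omega$ and outside $\Omega$, and mollify at scale
$t$. The $L^2$ error is at most $Ct^s$, and the gradient is at most $C/t$. By
(Q4) and Cauchy's estimate, these bounds become $Ct^c$ and $Ct^{-C}$ after
transport to $\D^+$. Now reflect, and take for $t$ a suitable power of $\ell$.
Since all these functions are bounded, the second bound in \eqref{smooth}
holds in each $L^q$ with $q<\infty$, with $c$ depending on $q$.

\emph{Step 1. The map $\Phi$ is close to the identity.}
Let $k=\rho^{-1/(2K)}$, so that $k^2\le N^{1/24}$. Proposition \ref{exist}
gives $F=e^{k\phi_1}\in\E_1$. This is \eqref{cgo} with $P_1=k\zeta+\log k$.
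Proposition \ref{shape} shows that $P_2=P_1$. Since $\widehat F\to0$ along the
negative real axis, we get $\widehat F=e^{k\phi_2}$. In particular
$TF=e^{k\phi_2}$ in $B_3$.

We claim that
\begin{equation}\label{flat}
|\phi_j(z)-z|\le Ck^{-c},\qquad z\in\overline\D,\quad j=1,2 .
\end{equation}
Write $e^{k\phi_j}=v+iu$ and put $H=v+i\gamma_j^\ell u$. In $B_3$ the system
\eqref{system} reads $\dzb v=-i\gamma_j\dzb u$. Hence
\[
\dzb H=i(\gamma_j^\ell-\gamma_j)\dzb u+iu\,\dzb\gamma_j^\ell\quad\text{in }B_3 .
\]
The quotient $H/(v+iu)$ has positive real part, and its modulus lies in
$[K^{-1},K]$. So the function $\psi=\phi_j+k^{-1}\Log(H/(v+iu))$ satisfies
$e^{k\psi}=H$ and $|\psi-\phi_j|\le C/k$. It equals $\phi_j$ outside $\D$. In
$B_3$ we have
\[
|\dzb\psi|=\frac{|\dzb H|}{k|H|}
\le C|\gamma_j-\gamma_j^\ell|\,|D\phi_j|+\frac C{k\ell}.
\]
On $\mathcal A$ we have $|\dzb\psi|\le e^{Ck-N/4}$ by \eqref{glue}, and
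$\dzb\psi=0$ outside $B_4$. By (Q3) and \eqref{smooth},
\[
\|\dzb\psi\|_{L^q}\le C\ell^c+C/(k\ell)
\]
for some $q>2$. Since $\psi-z=\dzb^{-1}\dzb\psi$, the same bound holds for
$\sup|\psi-z|$. The choice $\ell=k^{-1/2}$ proves \eqref{flat}.

Now we apply \eqref{local} to $g_1=F$. We have $\|F\|\le e^{Ck^2}$, and
$|F|\ge e^{-Ck}$ on $\overline\D$. Also $k\osc(\phi_j;z,\rho)\le C/k$ for
$z\in\overline\D$. It follows that
\[
|F(x)-TF(\Phi(x))|\le Ck^{-1}\big(|F(x)|+|TF(\Phi(x))|\big),\qquad x\in\overline\D .
\]
So the continuous function $k(\phi_2\circ\Phi-\phi_1)$ stays within distance
one of $2\pi i\mathbf Z$ on $\overline\D$. It is real on $[-1,1]$, and hence
bounded by one on $\overline\D$. With \eqref{flat} this gives
$|\Phi(x)-x|\le Ck^{-c}$. By \eqref{uniform} we conclude that
\begin{equation}\label{principal}
\vartheta:=\sup_{\D}|\Psi_1-\Psi_2|\le CN^{-c}.
\end{equation}

\emph{Step 2. The coefficients.}
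Write $\Psi_j=v_j+iu_j$, and put
$\varphi_j=(\gamma_1^\ell-\gamma_2^\ell)\gamma_j^\ell\in C_0^\infty(\D)$. By
\eqref{system} and the equation of $u_1$,
\begin{align*}
\int\varphi_1(\gamma_1\nabla u_1-\gamma_2\nabla u_2)\cdot\nabla u_1\,dx
&=-\int(v_1-v_2)\,d\varphi_1\wedge du_1,\\
\int\varphi_2\gamma_1\nabla u_1\cdot\nabla(u_1-u_2)\,dx
&=-\int(u_1-u_2)\gamma_1\nabla u_1\cdot\nabla\varphi_2\,dx .
\end{align*}
The right sides are at most $C\vartheta/\ell$ in modulus. On the left we
replace $\varphi_j$ by $(\gamma_1-\gamma_2)\gamma_j$. By (Q3) and
\eqref{smooth}, the error is at most $C\ell^c$. When we subtract the two
identities, the terms containing $\nabla u_1\cdot\nabla u_2$ cancel. Since
$J_{\Psi_1}=\gamma_1|\nabla u_1|^2$, we obtain
\[
\int_{\D}(\gamma_1-\gamma_2)^2J_{\Psi_1}\,dx\le C\ell^c+C\vartheta/\ell .
\]
By \eqref{principal}, the right side is at most $CN^{-c}$ when $\ell$ is a
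small negative power of $N$.

Finally, let $U=\Psi_1(\D^+)$ and $\Theta=(\Psi_1\circ\kappa)^{-1}:U\to\Omega$.
The bounded function $e=(\gamma_1-\gamma_2)^2\circ\Theta$ has integral at most
$CN^{-c}$ over $U$. By (Q3) and (Q4), $\Theta$ is the restriction of a map
from a fixed compact family of uniformly quasiconformal maps. So $J_\Theta$ is
bounded in $L^q(U)$ for some $q>1$. H\"older's inequality gives
\[
\int_\Omega(\gamma_1-\gamma_2)^2dx=\int_Ue\,J_\Theta\,dx
\le C\Big(\int_Ue\,dx\Big)^{1-1/q}\le CN^{-c}.
\]
This completes the proofs of Theorems \ref{iso} and \ref{finite}.
\end{proof}

\section{\bf Appendix}

A real cubic polynomial with leading coefficient $\tau/3>0$ can be written
uniquely as
\[
P(\zeta)=p_0+\frac{w^3}3+bw,\qquad w=\tau^{1/3}(\zeta-\xi),\qquad p_0,b,\xi\in\R .
\]
We put
\[
A(b)=\int_{-\infty}^{\infty e^{i\pi/3}}e^{w^3/3+bw}\,dw,\qquad
Z(P)=\int_{-\infty}^{\infty e^{i\pi/3}}e^{P}\,d\zeta=e^{p_0}\tau^{-1/3}A(b).
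\]
Let $b_+=\max(b,0)$ and $\zeta_P=\xi+i\tau^{-1/3}\sqrt{b_+}$. Let
$\mathcal C$ be the contour that comes in to $\zeta_P$ along the ray
$\zeta_P+e^{13\pi i/12}\R_+$ and leaves along the ray $\zeta_P+e^{i\pi/3}\R_+$.
By Cauchy's theorem, $Z(P)=\int_{\mathcal C}e^Pd\zeta$.

\begin{proposition}\label{airy}
{\bf A)} The function $A$ has no real zeros, and $A(b)/|A(b)|\to1$ as
$b\to-\infty$. As $b\to+\infty$,
\[
A(b)=\sqrt\pi\,b^{-1/4}\big(e^{i(\frac23b^{3/2}+\frac\pi4)}+o(1)\big).
\]
{\bf B)} If $Z(P)/|Z(P)|\in\{\lambda_0,\lambda_1,\lambda_2\}$, then
\[
\int_{\mathcal C}e^{\tau|\zeta-\zeta_P|^3/12}\,|e^{P}|\,|d\zeta|\le C|Z(P)|,
\]
where $C$ is an absolute constant.
\end{proposition}

\begin{proof}
The contour integrals for the Airy functions \cite[\S9.5]{NIST} give
\[
A(b)=\pi\big(\operatorname{Bi}(-b)+i\operatorname{Ai}(-b)\big).
\]
The real functions $\operatorname{Ai}$ and $\operatorname{Bi}$ have nonzero
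Wronskian, so they have no common zero. The other assertions of A) follow from
their standard asymptotics \cite[\S9.7]{NIST}.

Under the hypothesis of B), part A) shows that $b\ge-b_0$ for an absolute
constant $b_0$. It then shows that $|A(b)|\ge c(1+b_+)^{-1/4}$. On
$\mathcal C$ we have $w=i\sqrt{b_+}+t$, where $\arg t$ is $\pi/3$ or
$13\pi/12$. On both rays
\[
\re(it^2)\le-|t|^2/2,\qquad\re(t^3/3)\le-|t|^3/5 .
\]
If $b\ge0$, then
\[
w^3/3+bw=\tfrac23ib^{3/2}+i\sqrt b\,t^2+t^3/3 .
\]
If $-b_0\le b<0$, then $w=t$ and $|bw|\le b_0|t|$. In both cases
\[
|e^{w^3/3+bw}|\le C\exp\big(-\tfrac12\sqrt{b_+}\,|t|^2-\tfrac16|t|^3\big).
\]
Since $\tau|\zeta-\zeta_P|^3=|t|^3$, the integral in B) is at most
\[
Ce^{p_0}\tau^{-1/3}(1+b_+)^{-1/4}\le C|Z(P)|.\qedhere
\]
\end{proof}

The last proposition approximates a local solution by a global one, at a cost
that is polynomial in the radius.

\begin{proposition}\label{runge}
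Let $B(x,2R)\subset\D^+$ and $0<r\le R$. Let $g$ solve \eqref{system} in
$B(x,R)$, with $|g|\le1$. Then there is $p\in\E_j$ such that
\[
\|p\|\le CR^{-C},\qquad\sup_{B(x,r)}|g-p|\le C(r/R)^2 .
\]
\end{proposition}

\begin{proof}
We may assume that $r/R$ is less than a small constant, since otherwise $p=0$
will do. Let $n=\lceil2K\rceil$, and choose distinct points
$z_1,\dots,z_n\in B(x,r)$. For $\phi\in\Sc$ let $Q_\phi$ be the real
polynomial of degree at most $2n-1$ with $Q_\phi(\phi(z_l))=g(z_l)$ for all
$l$. It is given by Lagrange interpolation at the points $\phi(z_l)$ and their
conjugates. If $Q_\phi$ is constant for one $\phi$, then it is the same
constant for all $\phi$, and it belongs to $\E_j$. Otherwise Proposition
\ref{exist} applies. In both cases we obtain $p=Q\circ\phi\in\E_j$, with
$Q=Q_\phi$ and $p(z_l)=g(z_l)$.

Let $t$ be the distance from $\phi(x)$ to $\phi(\partial B(x,R))$. By (Q3),
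\[
t\ge cR^K,\quad\phi(B(x,R))\subset B(\phi(x),Ct),\quad
\phi(B(x,r))\subset B(\phi(x),t/2).
\]
We may assume $Q\not\equiv0$ when estimating $p$. Then $Q$ has at most $2n-1$
zeros. So there is a circle about $\phi(x)$, with radius in $(t/2,t)$, whose
distance from all of them is at least $t/(8n)$.

Suppose that $|Q|>1$ on this whole circle. Then $Q-g\circ\phi^{-1}$ and $Q$
have the same winding number along it. The circle lies in $\HH$, where the
real polynomial $Q$ has at most $n-1$ zeros. On the other hand
$Q-g\circ\phi^{-1}=(p-g)\circ\phi^{-1}$ is quasiregular, because
\eqref{system} is linear. It has at least $n$ zeros inside the circle. This
contradicts (Q1).

Hence $|Q(\zeta')|\le1$ at some point $\zeta'$ of the circle. Comparing the
linear factors of $Q$ at $\zeta$ and at $\zeta'$, we get
\[
|Q(\zeta)|\le\big(1+8n|\zeta-\zeta'|/t\big)^{2n-1},\qquad\zeta\in\C .
\]
It follows that $\|p\|\le CR^{-C}$, and that $|p|\le C$ on $B(x,R)$.

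If $p-g$ is not identically zero, write $p-g=h\circ\psi$ as in (Q1). The
function $h$ is bounded by $C$ on $\D$ and vanishes at the $n$ points
$\psi(z_l)$. So $|h|$ is at most $C$ times the modulus of the Blaschke product
with these zeros. On $B(x,r)$ we have $|\psi|\le16(r/R)^{1/K}\le1/2$.
Therefore $|p-g|\le C(r/R)^{n/K}\le C(r/R)^2$ on $B(x,r)$.
\end{proof}

\end{document}
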